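\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newenvironment{demo}{\noindent\textbf{Proof:}}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

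\begin{document}

\title{\bf Sharp asymptotics of expanding fronts for a bistable damped wave
equation in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\alpha u_{tt}+u_t=\Delta u-V'(u)$ in $\R^d$, $d\ge2$,
with a bistable potential $V$. The relaxation time $\alpha>0$ is arbitrary, so
that no comparison principle is available. We prove that every bounded solution
which starts from smooth compactly supported data and invades the metastable
state converges to an expanding front, uniformly in $\R^d$. This front has the
one-dimensional profile, and it lags behind the planar front by an explicit
multiple of $\ln t$ plus a continuous function of the direction. No assumption
is made on the symmetry, sign or shape of the data. The proof shows that, in a
suitable Lorentz frame, an exponential of the front position asymptotically
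solves the heat equation in the transverse variables.\\[1mm]
{\bf Keywords:} damped wave equation, expanding front, logarithmic delay,
Lyapunov function, Liouville theorem.\\[1mm]
{\bf AMS classification codes:} 35B40, 35B53, 35C07, 35L71.
\end{abstract}

\section{Introduction}

This paper describes how a stable phase spreads through space under the
semilinear damped wave equation
\begin{equation}\label{eq}
  \alpha u_{tt}+u_t \,=\, \Delta u-V'(u)~,\qquad x\in\R^d~,\quad t\ge0~,
\end{equation}
where $d\ge2$, $\alpha>0$, and $V$ has two wells of unequal depth. Such
equations model phase transitions and spreading populations when inertia, or
the finite speed of the individuals, cannot be neglected.

For the parabolic equation $\alpha=0$, the fate of a localized nucleus is well
understood. Aronson \& Weinberger \cite{AW} proved that a large nucleus grows
in all directions at the speed $c_*$ of the planar front, and Jones \cite{Jo}
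showed that it becomes round. The interface is delayed by
$\frac{d-1}{c_*}\ln t$, up to a shift which depends on the direction: see
Uchiyama \cite{Uc}, Yagisita \cite{Ya}, Roussier \cite{Ro}, and Roquejoffre \&
Roussier-Michon \cite{RR}. For general data these results depend on the
comparison principle, which holds for \eqref{eq} only if
$4\alpha\sup V''\le1$.

In one dimension, Gallay \& Joly \cite{GJ} removed this restriction. Building
on the variational method of Risler \cite{Ri1,GR}, they established the global
stability of the travelling front for every $\alpha>0$. Risler extended their
theorem to hyperbolic gradient systems on the line \cite{Ri2}. In higher
dimensions he treated radial solutions of parabolic gradient systems
\cite{Ri3} and, without symmetry, the solutions which do not invade
\cite{Ri4}. The convergence theorems that we know for non-radial fronts in the
absence of a maximum principle, such as \cite{Ro,dRvW}, concern small
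perturbations of a given front. Our purpose is to obtain the complete
asymptotics of the invading solutions of \eqref{eq}, for all $\alpha>0$ and
all $d\ge2$.

\medskip
We assume that $V\in C^\infty(\R)$, that $V'$ has exactly three zeros
$0<\vartheta<1$, and that
\begin{equation}\label{hyp}
  V(1)<V(0)=0~,\qquad V''(0)>0~,\quad V''(\vartheta)<0~,\quad V''(1)>0~.
\end{equation}
The standard example is $V'(u)=u(u-\vartheta)(u-1)$ with $0<\vartheta<1/2$. We
fix $\epsilon_0>0$ such that $V(1-\epsilon_0)<0$ and $V''(u)>0$ whenever
$|u|\le\epsilon_0$ or $|u-1|\le\epsilon_0$. There is a unique $c_*>0$ for which
the problem
\begin{equation}\label{hdef}
  h''+c_*h'=V'(h)~,\qquad h(-\infty)=1~,\quad h(0)=\epsilon_0~,\quad
  h(+\infty)=0
\end{equation}
has a solution. This solution is unique and $h'<0$. Its higher derivatives are
$O(|h'|)$, and it decays at $+\infty$ at an exponential rate larger than $c_*$.
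The planar fronts of \eqref{eq} are the translates of
$h(\gamma_*x\cdot\omega-c_*t)$, where $|\omega|=1$ and
$\gamma_*=\sqrt{1+\alpha c_*^2}$. Their speed is $s_*=c_*/\gamma_*$. Finally,
the energy
\[
  E(t)\,=\,\int_{\R^d}\Bigl(\frac\alpha2u_t^2+\frac12|\nabla u|^2+V(u)\Bigr)\dd x
\]
of a solution of \eqref{eq} is nonincreasing.

\begin{theorem}\label{main}
Let $d\ge2$, $\alpha>0$, and let $V$ be as above. Let $u$ be a bounded global
solution of \eqref{eq} whose initial data $u(\cdot,0)$, $u_t(\cdot,0)$ belong
to $C_c^\infty(\R^d)$. The following assertions are equivalent.\\[1mm]
{\bf a)} $u(\cdot,t)\to1$ locally uniformly as $t\to+\infty$.\\
{\bf b)} $E(t)<0$ for some $t\ge0$.\\
{\bf c)} There is a continuous function $\sigma_\infty:S^{d-1}\to\R$ such that
\begin{equation}\label{conv}
  \sup_{x\neq0}\,\Bigl|u(x,t)-h\Bigl(\gamma_*|x|-c_*t+\frac{d-1}{c_*}\ln t
  -\sigma_\infty\bigl(x/|x|\bigr)\Bigr)\Bigr|
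  \,\xrightarrow[t\to+\infty]{}\,0~.
\end{equation}
\end{theorem}

\noindent{\bf Remarks:}\\
{\bf 1.} The substance of the theorem is \eqref{conv}. It locates the interface
in the direction $\omega$ at the distance
\[
  s_*t-\frac{d-1}{c_*\sqrt{1+\alpha c_*^2}}\,\ln t
  +\frac{\sigma_\infty(\omega)}{\gamma_*}+o(1)
\]
from the origin. The data may change sign, have any velocity, and contain many
nuclei. The theorem says in particular that the collisions between these nuclei
leave no defect, neither on the front nor behind it.\\[1mm]
{\bf 2.} For the cubic nonlinearity in dimensions $2$ and $3$, all solutions
with such data are global and bounded, see Proposition~\ref{bounds}. In higher
dimensions we keep boundedness as a hypothesis.\\[1mm]
{\bf 3.} The shift $\sigma_\infty$ is not constant in general, as a translation
of the data already shows. Our proof uses compactness at several places and
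gives no rate of convergence in \eqref{conv}.

\medskip
Let us explain the origin of the logarithm. Fix a direction $\omega$, and
observe the solution in the Lorentz frame which moves at speed $s_*$ along
$\omega$. Call $y$ the longitudinal variable, $z\in\R^{d-1}$ the transverse
one, and $\tau$ the time. Then \eqref{eq} becomes a damped wave equation in
$(z,\tau)$ for a function with values in $L^2(e^{c_*y}\dd y)$. Its potential
energy is nonnegative and vanishes on the curve formed by the profiles
$h(\cdot-\sigma)$. This curve tends to the origin as $\sigma\to-\infty$, and
its arc length $w$ is proportional to $e^{c_*\sigma/2}$. If the solution stays
near the curve, $w$ should obey the heat equation in $\R^{d-1}$. It then decays
like $\tau^{-(d-1)/2}$, which means that
$\sigma\approx-\frac{d-1}{c_*}\ln\tau$.

There are two obstacles to this argument. First, the solution is not known to
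resemble a front anywhere. We shall define an amplitude $W\ge0$ which equals
$w$ where the solution is close to a planar front, and show that the remaining
region is controlled by the dissipation of energy. The second obstacle is more
serious. Two pieces of front could meet along a permanent groove, where $W$
would vanish and lose mass, and the heat equation would then fail. We exclude
this by a Liouville theorem for travelling waves, which we convert into an
$H^2$ estimate on $W$. The maximum principle is thus applied to limiting
elliptic problems, and never to \eqref{eq}.

Several tools are borrowed. The weighted energies in moving frames and the use
of an invasion point come from \cite{Mu,Ri1,GR,GJ}. The Liouville theorem
combines Jones's reflection argument \cite{Jo}, the sliding method of
\cite{BHM}, and a result of Liu, Wang, Wei \& Wu \cite{LWWW}. Writing the
one-dimensional energy as a square is a known device, see for instance
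\cite{AHR}. The Cole--Hopf linearization of the equation for the position of a
front is classical, see \cite{dRvW} for a recent account. The compactness
argument of Section~\ref{sec6} is in the spirit of Avellaneda \& Lin \cite{AL}.

Section~\ref{sec2} contains the uniform bounds and the Liouville theorem. The
energy estimates are derived in Section~\ref{sec3}, and used in
Section~\ref{sec4} to identify the invasion speed. Section~\ref{sec5}, where
$W$ is constructed, is the heart of the proof. We show in Section~\ref{sec6}
that $W$ solves the heat equation at large scales, and in Section~\ref{sec7}
that its mass has a positive limit. This gives \eqref{conv} near the front and
ahead of it. The interior region is treated in Section~\ref{sec8}.

\medskip\noindent{\bf Notations.} We set $k=d-1$ and
$\la z\ra=\sqrt{1+|z|^2}$. The letters $C$ and $\kappa$ denote large and small
positive constants. They may depend on $d$, $\alpha$, $V$, the solution $u$ and
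the speed of the frame, but not on the direction $\omega$. We write $A\simeq B$
if $\kappa B\le A\le CB$.

\section{Uniform bounds and rigidity of travelling waves}\label{sec2}

The first result of this section provides compactness, and the second one
identifies the limits. Below, $H^m_\ul$ is normed by the supremum of the $H^m$
norms over all unit balls.

\begin{prop}\label{bounds}
Let $u$ be a solution of \eqref{eq} with data in $C_c^\infty(\R^d)$.\\
{\bf a)} If $u$ is global and bounded, all its derivatives are bounded on
$\R^d\times[0,\infty)$.\\
{\bf b)} If $d\le3$, $|V''(u)|\le C(1+u^2)$ and
$uV'(u)\ge\kappa(u^2+V(u))-C$, then $u$ is global and bounded.
\end{prop}

\begin{demo}
Write $\alpha u_{tt}+u_t-\Delta u+u=g$ with $g=u-V'(u)$. Multiply by
$e^{-\epsilon|x-x_0|}(u_t+\kappa u)$, with $\epsilon\ll\kappa\ll1$, and do the
same for the spatial derivatives of $u$. This gives, for each $m\ge0$,
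\begin{equation}\label{ul}
  \|u(t)\|_{H^{m+1}_\ul}^2+\|u_t(t)\|_{H^m_\ul}^2\,\le\,
  C+C\sup_{B,\ t'\le t}\int_{(t'-1)_+}^{t'}\|g\|_{H^m(B)}^2~,
\end{equation}
where $B$ ranges over the unit balls. If $u$ is bounded, Moser's inequality
gives $\|g\|_{H^m(B)}\le C\|u\|_{H^m(B)}$. Thus a) follows by induction on $m$,
the time derivatives being given by the equation.

Under the assumptions of b), the same multiplier applied to \eqref{eq} bounds
$(u,u_t)$ in $H^1_\ul\times L^2_\ul$, as in \cite[Section~2]{GJ}. Hence $V'(u)$
is bounded in $L^2_\ul$. Consequently $u$ is bounded in $L^4_tL^{12}_x$ on unit
cylinders, by Sobolev's inequality if $d=2$, and by Strichartz's inequality and
the finite speed of propagation if $d=3$. Since
\[
  \|g\|_{H^1(B)}\,\le\,C\bigl(1+\|u\|_{L^{12}(B)}^2\bigr)\|u\|_{W^{1,3}(B)}
  \,\le\,C\bigl(1+\|u\|_{L^{12}(B)}^2\bigr)\|u\|_{H^2(B)}^{1/2}~,
\]
inequality \eqref{ul} with $m=1$ bounds $u$ in $H^2_\ul\subset L^\infty$.
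\end{demo}

We now consider the bounded solutions of
\begin{equation}\label{tw}
  u_{yy}+cu_y+\Delta_zu\,=\,V'(u)~,\qquad (y,z)\in\R\times\R^k~.
\end{equation}
They form a compact family in $C^2_\loc$ and take their values in $[0,1]$, by
the maximum principle. For the same reason, $u\le\epsilon_0$ everywhere implies
$u\equiv0$, and $u\ge1-\epsilon_0$ everywhere implies $u\equiv1$. We use two
known results.
\begin{itemize}
\item[(AW)] There is $R_1>0$ such that the solution of $u_t=\Delta u-V'(u)$
with initial data $(1-\epsilon_0){\bf 1}_{B_{R_1}}$ converges to $1$ uniformly
on $\{|x|\le c't\}$, for every $c'<c_*$ \cite{AW}.
\item[(S)] Every bounded stable solution of $\Delta u=V'(u)$ in $\R^n$ is
constant. This is the main theorem of \cite{LWWW}. Its hypotheses hold because
the zeros of $V'$ are nondegenerate and the three critical values of $V$ are
distinct, so that there is no heteroclinic orbit when $n=1$.
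\end{itemize}

\begin{prop}\label{liouville}
Let $0<c\le c_*$. There is $\eta>0$ with the following property. If
$u\not\equiv0$ is a bounded solution of \eqref{tw} such that $u\le\epsilon_0$
on $\{y\ge\eta|z|\}$, then $c=c_*$ and $u=h(y-\sigma)$ for some $\sigma\in\R$.
\end{prop}

\begin{demo}
{\em Step 1.} Suppose first that $u\not\equiv0$ and that $u\le\epsilon_0$ on
$\{y\ge0\}$. We claim that $u\to1$ as $y\to-\infty$, locally uniformly in $z$.
The function $\tilde u=u(y-ct,z)$ solves the parabolic equation. Fix
$\lambda\in\R$, and set $g=\tilde u(y,z,t)-\tilde u(2\lambda-y,z,t)$ for
$y\ge\lambda$. If $t\le\lambda/c$, both terms lie in $[0,\epsilon_0]$ wherever
$g>0$. Hence $g_+$ is a bounded ancient subsolution of
$\partial_t-\Delta+\kappa$ which vanishes at $y=\lambda$. So $g\le0$ for
$t\le\lambda/c$, and then for all $t$ by comparison. This proves that
$u_y\le0$.

Therefore $u$ increases, as $y\to-\infty$, to a solution $u_-(z)$ of
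$\Delta u_-=V'(u_-)$, and $u<u_-$ by the strong maximum principle. The positive
function $u_--\tilde u$ tends to zero locally as $t\to+\infty$. It solves a
linear parabolic equation whose potential converges locally to $V''(u_-)$. If
$-\Delta+V''(u_-)$ had a negative Dirichlet eigenvalue on some ball of $\R^d$,
this function would grow exponentially. Thus $u_-$ is stable, and
$u_-\equiv1$ by (S).

{\em Step 2.} By Step 1 and compactness, there are $\eta,K>0$ such that every
bounded solution with $u(0)=\epsilon_0$ and $u\le\epsilon_0$ on
$\{y\ge2\eta|z|\}$ satisfies $u\ge1-\epsilon_0$ on a ball of radius $R_1$
centered within distance $K$ of the origin. Apply (AW) to $\tilde u$. For every
$c'<c_*$ and all large $t$, we find that $u\ge1-\epsilon_0$ on the ball of
radius $c't$ centered at $(-ct,0)$. If $c<c_*$ these balls cover $\R^d$, which
is absurd. So $c=c_*$. Taking $c'$ close to $c_*$, we obtain
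\begin{equation}\label{cone}
  u\ge1-\epsilon_0\quad\hbox{on}\quad\{y\le-\delta|z|-C_\delta\}~,
  \qquad\hbox{for every }\delta>0~,
\end{equation}
where $C_\delta$ does not depend on $u$.

{\em Step 3.} Let $u$ be as in the statement, and let
$\bar y(z)=\sup\{y\,|\,u(y,z)\ge\epsilon_0\}$. Given $z_0$, the upper
semi-continuous function $\bar y(z)-2\eta|z-z_0|$ reaches its maximum at some
point $z_1$. Step 2 applies with $(\bar y(z_1),z_1)$ as the origin. Hence
$c=c_*$ and $\bar y(z_0)\ge\bar y(z_1)-\eta|z_1-z_0|-C_\eta$. On the other hand
$\bar y(z_1)\ge\bar y(z_0)+2\eta|z_1-z_0|$, so that $|z_1-z_0|\le C$.
Increasing $C_\delta$, we deduce from \eqref{cone} that, for all $z,z_0$ and
$\delta$,
\begin{equation}\label{cone2}
  u(y,z)\ge1-\epsilon_0\quad\hbox{if}\quad
  y\le\bar y(z_0)-\delta|z-z_0|-C_\delta~.
\end{equation}

{\em Step 4.} Fix $\zeta\in\R^k$ and set $u^s(y,z)=u(y+s,z+s\zeta)$. By
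\eqref{cone2} with $\delta|\zeta|\le1/2$, there is $s_1$ such that
\begin{equation}\label{alt}
  \hbox{for } s\ge s_1\hbox{, at each point, either } u^s\le\epsilon_0
  \hbox{ or } u\ge1-\epsilon_0~.
\end{equation}
Suppose that $\sup(u^s-u)>0$ for some $s$. Translating along a maximizing
sequence, we obtain in the limit a point where $u^s>u$ and $V'(u^s)\le V'(u)$.
As $V'$ increases on $[0,\epsilon_0]$ and on $[1-\epsilon_0,1]$, there are
points where $u^s>u$, $u^s>\epsilon_0$ and $u<1-\epsilon_0$. In particular
$u^s\le u$ for $s\ge s_1$.

Let $s_0\ge0$ be the smallest number such that $u^s\le u$ for all $s\ge s_0$,
and assume that $s_0>0$. Take points as above for a sequence
$s_n\uparrow s_0$. Translating them to the origin, we get a limit $u_\infty$
with $u_\infty^{s_0}\le u_\infty$ and
$u_\infty^{s_0}(0)=u_\infty(0)\in[\epsilon_0,1-\epsilon_0]$. By the strong
maximum principle, $u_\infty^{s_0}\equiv u_\infty$. Using \eqref{alt} with a
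large multiple of $s_0$, we see that $u_\infty$ omits the interval
$(\epsilon_0,1-\epsilon_0)$. Hence $u_\infty\equiv0$ or $u_\infty\equiv1$, a
contradiction. Thus $u_y+\zeta\cdot\nabla_zu\le0$ for all $\zeta$. So $u$
depends on $y$ only and decreases from $1$ to $0$, which means that it is a
translate of $h$.
\end{demo}

\section{Energy estimates in a Lorentz frame}\label{sec3}

From now on $u$ is a solution as in Theorem~\ref{main}. Its data are supported
in some ball $B_{R_0}$, so that $u$ vanishes for $|x|\ge R_0+t/\sqrt\alpha$. We
extend $u$ by zero to $t<0$. Given $c>0$ and $\omega\in S^{d-1}$, we set
$\gamma=\sqrt{1+\alpha c^2}$ and $u(x,t)=U(y,z,\tau)$, where
\[
  y=\gamma\,x\cdot\omega-ct~,\qquad \tau=\gamma t-\alpha c\,x\cdot\omega~,
  \qquad z=x-(x\cdot\omega)\omega\in\omega^\perp\cong\R^k~.
\]
Fix any $\tau_0>\alpha cR_0$. For $\tau\ge\tau_0$, the function $U$ is smooth
and all its derivatives are bounded. On its support we have $|y|+|z|\le C\tau$
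and $t/C\le\tau\le C(1+t)$. Writing $U'=\partial_yU$, $\dot U=\partial_\tau U$,
and reserving $\nabla$ and $\Delta$ for the variable $z$ until the end of
Section~\ref{sec7}, we obtain
\begin{equation}\label{eqU}
  f\,:=\,\alpha\ddot U+\gamma\dot U\,=\,U''+cU'+\Delta U-V'(U)~.
\end{equation}
Unlike the Galilean change of variables used in \cite{GJ}, this one produces
no mixed derivative.

\subsection{Frames of arbitrary speed}

Let $\la g_1,g_2\ra=\int_\R e^{cy}g_1g_2\dd y$, with associated norm
$\|\cdot\|$. These are functions of $(z,\tau)$, and integrals without further
indication are taken over $z\in\R^k$. Since $\la g,g'\ra=-\frac c2\|g\|^2$, we
have the Poincar\'e inequality $\|g\|\le\frac2c\|g'\|$. We introduce
\[
  \EE(U)=\int_\R e^{cy}\Bigl(\frac12U'^2+V(U)\Bigr)\dd y~,\qquad
  D\EE(U)=-U''-cU'+V'(U)~,
\]
so that \eqref{eqU} reads $f=\Delta U-D\EE(U)$. A translation in $y$ multiplies
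$\EE$ by an exponential factor, whence
\begin{equation}\label{transl}
  \la D\EE(U),U'\ra\,=\,-c\,\EE(U)~.
\end{equation}
The energy density
$\en=\frac\alpha2\|\dot U\|^2+\frac12\|\nabla U\|^2+\EE(U)$ satisfies
\begin{equation}\label{energy}
  \partial_\tau\en\,=\,\dv\la\dot U,\nabla U\ra-\gamma\|\dot U\|^2~.
\end{equation}
In particular $E_c(\tau)=\int\en$ is nonincreasing. We also set
\[
  \NN(g)=\alpha\|\dot g\|^2+\|g'\|^2+\|\nabla g\|^2~,\qquad
  \MM(g)=\alpha\la g,\dot g\ra+\frac\gamma2\|g\|^2~.
\]
If $\alpha\ddot g+\gamma\dot g=g''+cg'+\Delta g+b$, then
\begin{equation}\label{NM}
\begin{aligned}
  \partial_\tau\NN(g)&=2\dv\la\dot g,\nabla g\ra-2\gamma\|\dot g\|^2
  +2\la\dot g,b\ra~,\\
  \partial_\tau\MM(g)&=\dv\la g,\nabla g\ra+2\alpha\|\dot g\|^2-\NN(g)
  +\la g,b\ra~.
\end{aligned}
\end{equation}
This applies to $g=U$ and to $g=\dot U$, and in both cases $|b|\le C|g|$.

A smooth function $\psi(z)>0$ will be called a {\em weight of scale $r$} if
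$|\nabla\psi|\le\psi/r$ and $|\Delta\psi|\le d\,\psi/r^2$. The functions
$e^{\pm\la(z-z_0)/r\ra}$ are examples, and the constant $1$ has scale
$r=\infty$. We always assume that $r\ge r_0$, where $r_0$ is a large constant
which will be increased finitely many times.

\begin{lemma}\label{e1}
There is a density $\en_1$ with $\en_1-\en\simeq\NN(\dot U)$ such that, for
every weight of scale $r$,
\begin{equation}\label{E1}
  \frac{\dd}{\dd\tau}\int\psi\en_1+\kappa\int\psi\NN(\dot U)\,\le\,
  \frac C{r^2}\int\psi\|\nabla U\|^2~.
\end{equation}
\end{lemma}

\begin{demo}
For $\kappa_0>0$ small, $\tilde\NN=\NN(\dot U)+\kappa_0\MM(\dot U)$ is
equivalent to $\NN(\dot U)$. By \eqref{NM} and \eqref{energy},
\[
  \frac{\dd}{\dd\tau}\int\psi\tilde\NN+\kappa\int\psi\NN(\dot U)
  \le C\int\psi\|\dot U\|^2~,\qquad
  \frac{\dd}{\dd\tau}\int\psi\en+\frac\gamma2\int\psi\|\dot U\|^2
  \le\frac C{r^2}\int\psi\|\nabla U\|^2~.
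\]
We take $\en_1=\en+\kappa_1\tilde\NN$ with $\kappa_1>0$ small.
\end{demo}

We measure the local size of the solution and of its time derivative by the
convolutions in $z$
\[
  \Lambda\,=\,e^{-2a\la z\ra}*\NN(U)~,\qquad
  \FF\,=\,e^{-a\la z\ra}*\NN(\dot U)~,
\]
where $a>0$ is small and will be fixed in Lemma~\ref{flat}. By \eqref{NM} and
the form of the kernels,
\begin{equation}\label{logder}
  |\dot\Lambda|+|\nabla\Lambda|+|\nabla^2\Lambda|\le C\Lambda~,\qquad
  |\dot\FF|+|\nabla\FF|+|\nabla^2\FF|\le C\FF~.
\end{equation}
Moreover $\int\psi\Lambda\simeq\int\psi\NN(U)$ and
$\int\psi\FF\simeq\int\psi\NN(\dot U)$ for all weights. The {\em invasion
point} is
\[
  \bar y(z,\tau)=\sup\{y\,|\,|U(y,z,\tau)|\ge\epsilon_0\}\in[-\infty,\infty)~,
\]
and we set $\mu=e^{c\bar y}$. As $U$ is Lipschitz, we have $\mu\le C\Lambda$.
As $V(u)$ and $uV'(u)$ are nonnegative for $|u|\le\epsilon_0$, we have
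\begin{equation}\label{mu}
  \la U,V'(U)\ra\ge-C\mu~,\qquad \EE(U)\ge\tfrac12\|U'\|^2-C\mu~.
\end{equation}
Finally, the {\em invasion speed} in the direction $\omega$ is
\[
  \bar s(\omega)=\limsup_{t\to+\infty}\,\frac1t\,
  \sup\{x\cdot\omega\,|\,|u(x,t)|\ge\epsilon_0\}~.
\]

\begin{lemma}\label{speedlem}
{\bf a)} If $\bar s(\omega)<c/\gamma$, then $E_c(\tau)\ge0$ for all
$\tau\ge\tau_0$.\\
{\bf b)} If $\sup_z\Lambda$ is bounded, then $\bar s(\omega)\le c/\gamma$. If
it decays exponentially in $\tau$, then $\bar s(\omega)<c/\gamma$.
\end{lemma}

\begin{demo}
If $\bar s(\omega)<c/\gamma$, then $\bar y\le C-\kappa\tau$, so $\int\mu$
decays exponentially. By \eqref{mu} we have $E_c\ge-C\int\mu$, and a) follows
because $E_c$ is nonincreasing. Part b) is a consequence of $\mu\le C\Lambda$.
\end{demo}

\subsection{The critical frame}

When $c=c_*$, the energy density has a sign and is itself dissipated.

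\begin{prop}\label{critical}
Let $c=c_*$. Then $\EE(U)\ge0$, and there is a density
$\nn\simeq\NN(U)+\NN(\dot U)$ such that, for every weight of scale $r$,
\begin{equation}\label{E2}
  \frac{\dd}{\dd\tau}\int\psi\nn+\kappa\int\psi\en_1\,\le\,
  \frac C{r^2}\int\psi\nn~.
\end{equation}
\end{prop}

\begin{demo}
Let $p=h'\circ h^{-1}$ on $(0,1)$ and $p=0$ elsewhere, and let
$\beta(u)=-\int_0^up$. Then $p$ is Lipschitz and $p^2\le C\beta\le Cu^2$. By
\eqref{hdef} we have $V=\frac12p^2-c\beta$ on $[0,1]$, and
$V\ge\frac12p^2-c\beta$ elsewhere. Set
\[
  \rho=\int_\R e^{cy}\beta(U)\dd y~,\qquad q=U'-p(U)~.
\]
An integration by parts gives $c\rho=\la p(U),U'\ra$, hence
$\EE(U)\ge\frac12\|q\|^2$. In particular $\|U'\|^2\le C(\rho+\en)$.

Now take the scalar product of \eqref{eqU} with $-U'$, and use \eqref{transl}.
With $J=-\la\dot U,U'\ra$, we have $J=\dot\rho-\la\dot U,q\ra$ and similarly
$-\la\nabla U,U'\ra=\nabla\rho-\la\nabla U,q\ra$. We obtain
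\[
  \partial_\tau(\gamma\rho+\alpha J)+c\,\en\,=\,\Delta\rho
  -\dv\la\nabla U,q\ra+\gamma\la\dot U,q\ra+c\alpha\|\dot U\|^2~.
\]
Since $|\la\nabla U,q\ra|\le\en$, this yields
\[
  \frac{\dd}{\dd\tau}\int\psi(\gamma\rho+\alpha J)+\frac c2\int\psi\en
  \,\le\,\frac C{r^2}\int\psi\rho+C\int\psi\|\dot U\|^2~.
\]
In view of \eqref{E1}, the density $\nn=\gamma\rho+\alpha J+K\en_1$ has the
required properties if $K$ is large.
\end{demo}

Taking $\psi=1$, we see that $\int\nn$ is nonincreasing when $c=c_*$. By
Lemma~\ref{speedlem}, it follows that $\bar s(\omega)\le s_*$ for all $\omega$.

\section{Identification of the invasion speed}\label{sec4}

We first show that $U$ is close to a planar front wherever its time derivative
is small compared with its size.

\begin{lemma}\label{flat}
Let $0<c\le c_*$, and let $a>0$ be small enough. Consider a sequence of
directions $\omega_n$ and of points $(z_n,\tau_n)$ at which $\Lambda>0$ and
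$\FF/\Lambda\to0$. Then $c=c_*$. Moreover, if $y_n=\bar y(z_n,\tau_n)$, then
$\Lambda(z_n,\tau_n)\le Ce^{cy_n}$ for large $n$, with $C$ independent of the
sequence, and
\[
  U(y_n+y,z_n+z,\tau_n)\to h(y)~,\qquad \dot U(y_n+y,z_n+z,\tau_n)\to0
  \qquad\hbox{in }C^\infty_\loc(\R^d)~.
\]
The first convergence is uniform on $\{y\ge-K,\ z=0\}$ for every $K$.
\end{lemma}

\begin{demo}
We work at time $\tau_n$. Take the scalar product of \eqref{eqU} with
$e^{-2a\la z-z_n\ra}U$ and integrate in $z$. If $a$ is small, \eqref{mu} and
Poincar\'e's inequality give
$\Lambda(z_n)\le C(e^{-2a\la z\ra}*\mu)(z_n)+C\FF(z_n)$. For large $n$ the last
term is absorbed, and therefore
\[
  \Lambda(z_n)\,\le\,C\max_z\,\mu(z)e^{-a|z-z_n|}
  \,=\,C\mu(z_n')e^{-a|z_n'-z_n|}
\]
for some point $z_n'$. Let $y_n'=\bar y(z_n')$. By maximality, and by the
definition of $\FF$,
\[
  \bar y(z)\le y_n'+\frac ac|z-z_n'|~,\qquad
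  \FF(z_n')\le e^{a|z_n'-z_n|}\FF(z_n)=o(e^{cy_n'})~.
\]
The second relation shows that $\dot U$ and $\ddot U$, translated by
$(y_n',z_n')$, tend to zero in $L^2_\loc(\R^d)$, hence in $C^\infty_\loc$. Thus
every limit of $U(y_n'+y,z_n'+z)$ is a bounded solution of \eqref{tw}. It
equals $\epsilon_0$ at the origin, and is at most $\epsilon_0$ on
$\{y\ge a|z|/c\}$. If $a\le c\eta$, Proposition~\ref{liouville} shows that
$c=c_*$ and that the limit is $h(y)$.

It follows that $\bar y(z)-y_n'\to0$ uniformly for $|z-z_n'|\le1$. If we had
$|z_n'-z_n|>1$ for large $n$, moving $z_n'$ by one unit towards $z_n$ would
increase $\mu(z)e^{-a|z-z_n|}$. So $|z_n'-z_n|\le1$ and $y_n-y_n'\to0$. It
remains to prove the uniformity for large $y$. Around points
$(y_n'',z_n)$ with $y_n''-y_n\to+\infty$, the same argument produces a solution
of \eqref{tw} with $|u|\le\epsilon_0$ everywhere, and such a solution vanishes.
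\end{demo}

\begin{prop}\label{speed}
If $E(t)<0$ for some $t\ge0$, then $\bar s(\omega)=s_*$ for all $\omega$.
\end{prop}

\begin{demo}
For fixed $\tau>0$, the energy $E_c(\tau)$ is continuous in $c$ and converges
to $E(\tau)$ as $c\to0$. Hence Lemma~\ref{speedlem} gives $\bar s(\omega)>0$.
Assume that $\bar s(\omega)<s_*$, and choose $c\in(0,c_*)$ such that
$c/\gamma=\bar s(\omega)$. By Lemma~\ref{speedlem} we have $E_{c'}\ge0$ for all
$c'>c$, hence $E_c\ge0$. By Lemma~\ref{flat} we have $\Lambda\le C\FF$
everywhere, hence $\int\NN(U)\le C\int\NN(\dot U)$. These two facts imply that
$\int\en_1\simeq\int\NN(\dot U)$. Now \eqref{E1} with $\psi=1$ shows that this
quantity decays exponentially, and so does $\sup_z\Lambda$. This contradicts
Lemma~\ref{speedlem}\,b).
\end{demo}

In Sections~\ref{sec5} to \ref{sec7} we assume that $E(t)<0$ for some $t$, and
we take $c=c_*$, $\gamma=\gamma_*$. Note that $\Lambda>0$ everywhere, since
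otherwise $u$ would vanish identically for large times.

\section{Reduction to the heat equation}\label{sec5}

We now construct the amplitude $W$. It satisfies the heat equation up to a time
derivative and to terms which are superlinear in a quantity $\DD$. The
essential point is estimate \eqref{W4}, which bounds $\DD$, hence the second
derivatives of $W$, by the dissipation.

\begin{prop}\label{reduction}
There exist a smooth function $W(z,\tau)\ge0$, compactly supported in $z$, and
a function $\DD(z,\tau)\ge0$ with the following properties.\\[1mm]
{\bf a)} One has the pointwise bounds
\begin{gather}
  W+|\nabla W|+|\dot W|\le C\Lambda^{1/2}~,\qquad \Lambda\le C(W^2+\FF)~,
  \qquad |\nabla W|^2\le C(\en+\FF)~,\label{W1}\\
  \en_1\le C(|\nabla W|^2+\DD^2)~,\qquad
  \|\dot U\|+|\dot W|+|\nabla^2W|+\frac{|\nabla W|^2}W\le C\DD~.\label{W2}
\end{gather}
{\bf b)} On the set $\{W>0\}$,
\begin{equation}\label{W3}
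  \gamma\dot W-\Delta W=\dot g_1+g_2~,\qquad |g_1|\le C\|\dot U\|~,\quad
  |g_2|\le C\Bigl(\frac{\DD^{3/2}}{W^{1/2}}+\frac{\DD^2}W\Bigr)~.
\end{equation}
{\bf c)} For every weight of scale $r$ and every $\tau\ge\tau_0$,
\begin{equation}\label{W4}
  \int\psi\DD^2\,\le\,C\int\psi\NN(\dot U)+\frac C{r^2}\int\psi\en~.
\end{equation}
{\bf d)} At points where $\FF/\Lambda\to0$, one has
$We^{-c\bar y/2}\to\|h'\|$.
\end{prop}

\begin{demo}
Given a small $\delta>0$, we introduce the overlapping sets
\[
  \GG=\{\FF<\delta\Lambda\}~,\qquad \BB=\{\FF\ge\delta\Lambda/4\}~.
\]
In this proof, $o(1)$ denotes a quantity which tends to zero with $\delta$,
uniformly on $\GG$. The constants $C_0$ and $\kappa_0$ are independent of
$\delta$, whereas $C$ may depend on it. Steps 1 to 3 take place on $\GG$.

\medskip\noindent{\em Step 1: the position of the front.} By Lemma~\ref{flat},
$\bar y$ is continuous on $\GG$. The function
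$\sigma\mapsto\int_\R e^{cy}(U(y+\sigma)-h(y))h'(y)\dd y$ is $C^1$-close, on
$[\bar y-1,\bar y+1]$, to the one obtained by replacing $U$ with
$h(\cdot-\bar y)$. Here we use that $U$ and its derivatives are bounded, and
that $e^{cy}h'\in L^1(\R)$. The latter function has a positive derivative and
vanishes at $\bar y$. The former has therefore a unique zero
$\sigma=\bar y+o(1)$ in that interval, which is a smooth function of
$(z,\tau)$. We set
\[
  h_\sigma=h(\cdot-\sigma)~,\qquad v=U-h_\sigma~,\qquad
  w=\|h_\sigma'\|=\|h'\|e^{c\sigma/2}~,\qquad \varphi=-h_\sigma'/w~,
\]
so that $\la v,\varphi\ra=0$ and $w^2\simeq\Lambda$. Differentiating the
relation which defines $\sigma$, we obtain
\begin{equation}\label{sigma}
  |\dot\sigma|+|\nabla\sigma|+|\nabla^2\sigma|=o(1)~,\qquad
  |\nabla w|\le C_0\|\nabla U\|~,\qquad |\dot w|\le C_0\|\dot U\|~.
\end{equation}
By Lemma~\ref{flat} again, there is $\ell=\ell(\delta)\to\infty$ such that
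$|v|=o(1)$ for $y\ge\sigma-2\ell$. The two quantities to be estimated are
\[
  \Gamma_v=\|v'\|+\|\nabla v\|~,\qquad
  \Gamma_w=|\nabla^2w|+\frac{|\nabla w|^2}w~.
\]
If $\partial$ is a derivative with respect to $z$ or $\tau$, then
$\partial h_\sigma=\frac2c\varphi\,\partial w$,
$\la\partial\varphi,\varphi\ra=0$ and
$\|\partial\varphi\|\le C_0|\partial w|/w$. It follows that
\[
  \la\Delta h_\sigma,\varphi\ra=\frac2c\Delta w~,\qquad
  \|\Delta h_\sigma\|+w\|\Delta\varphi\|\le C_0\Gamma_w~.
\]
Finally, $D\EE(U)=\LL v+Q$, where
$\LL=-\partial_y^2-c\partial_y+V''(h_\sigma)$ and $|Q|\le C_0v^2$. The operator
$\LL$ is self-adjoint for $\la\cdot,\cdot\ra$, its essential spectrum is
positive, and $\varphi>0$ is its ground state, with $\LL\varphi=0$. Hence
\begin{equation}\label{gap}
  \la\LL g,g\ra\,\ge\,\kappa_0\bigl(\|g\|^2-\la g,\varphi\ra^2\bigr)~.
\end{equation}

\medskip\noindent{\em Step 2: the equation for $w$.} We take the scalar product
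of \eqref{eqU} with $\varphi$ and use $\Delta\la v,\varphi\ra=0$. This gives
\begin{equation}\label{tangent}
  \frac2c\Delta w=\la f,\varphi\ra+\RR~,\qquad
  \RR=2\la\nabla v,\nabla\varphi\ra+\la v,\Delta\varphi\ra+\la Q,\varphi\ra~.
\end{equation}
The norms $\|\nabla\varphi\|$, $\|\Delta\varphi\|$ and $\|v\varphi\|$ are all
$o(1)$. Therefore
\begin{equation}\label{Deltaw}
  |\Delta w|\,\le\,C_0\|f\|+o(1)\Gamma_v~.
\end{equation}
Since $|\varphi|\le C_0/w$, we also have
\begin{equation}\label{Rbound}
  |\RR|\,\le\,C_0\Gamma_v\Bigl(\frac{\Gamma_w^{1/2}}{w^{1/2}}
  +\frac{\Gamma_v+\Gamma_w}w\Bigr)~.
\end{equation}
Using $\la\dot U,\varphi\ra=\frac2c\dot w-\la v,\dot\varphi\ra$, we can rewrite
\eqref{tangent} as
\begin{equation}\label{eqw}
  \gamma\dot w-\Delta w\,=\,-\frac{\alpha c}2\,\partial_\tau\la\dot U,\varphi\ra
  +\frac c2\Bigl(\la\alpha\dot U+\gamma v,\dot\varphi\ra-\RR\Bigr)~.
\end{equation}

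\medskip\noindent{\em Step 3: the estimate of $v$.} Far behind the front, $v$
need not be small and $V''(U)$ may be negative. For this reason two multipliers
are needed. Let $\chi$ be a smooth function of $y-\sigma$, with values in
$[0,1]$, equal to $1$ for $y\ge\sigma-\ell$ and to $0$ for $y\le\sigma-2\ell$,
and such that $|\chi'|+|\nabla\chi|=o(1)$. We have
$\la\LL v,\chi^2v\ra=\la\LL(\chi v),\chi v\ra-\|\chi'v\|^2$, as well as
$|\la\chi v,\varphi\ra|=o(1)\|v\|$ and $|\chi Q|\le o(1)|v|$. Thus the scalar
product of \eqref{eqU} with $\chi^2v$ gives, by \eqref{gap},
\begin{equation}\label{mult1}
  \kappa_0\|\chi v\|^2\,\le\,\dv\la\nabla v,\chi^2v\ra
  +C_0(\|f\|+\Gamma_w)\Gamma_v+o(1)\Gamma_v^2~.
\end{equation}
The second multiplier is $v'=U'-h_\sigma'$. By \eqref{transl} we have
$-\la D\EE(U),v'\ra=c\,\EE(U)+\la Q,h_\sigma'\ra$, so that
\[
  \dv\la\nabla v,v'\ra+\frac c2\|\nabla v\|^2+c\,\EE(U)
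  \,=\,\la f-\Delta h_\sigma,v'\ra-\la Q,h_\sigma'\ra~.
\]
Here $|\la Q,h_\sigma'\ra|\le C_0\|\chi v\|^2+o(1)\|v\|^2$. Since
$\EE(h_\sigma)=0$ and $D\EE(h_\sigma)=0$,
\begin{equation}\label{bregman}
  \EE(U)=\frac12\|v'\|^2+\int_\R e^{cy}
  \Bigl(V(h_\sigma+v)-V(h_\sigma)-V'(h_\sigma)v\Bigr)\dd y~.
\end{equation}
The last integrand is $O(e^{cy}v^2)$. It is nonnegative where $\chi\ne1$,
because $h_\sigma$ is there close to the nondegenerate global minimum of $V$.
We conclude that
\[
  \frac c4\Gamma_v^2\,\le\,-\dv\la\nabla v,v'\ra+C_0\|\chi v\|^2
  +C_0(\|f\|+\Gamma_w)\Gamma_v+o(1)\Gamma_v^2~.
\]
Together with \eqref{mult1}, this yields a vector field $\mathbf{j}$ such that,
for small $\delta$,
\begin{equation}\label{normal}
  \Gamma_v^2\,\le\,\dv\mathbf{j}+C_0(\|f\|^2+\Gamma_w^2)~,\qquad
  |\mathbf{j}|\le C_0\Gamma_v^2~.
\end{equation}

\medskip\noindent{\em Step 4: definition of $W$ and $\DD$.} Let $\zeta$ be a
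smooth function of the ratio $\FF/(\delta\Lambda)$, with values in $[0,1]$,
equal to $1$ when the ratio is at most $1/4$ and to $0$ when it is at least
$1/2$. By \eqref{logder}, the derivatives $\dot\zeta$, $\nabla\zeta$,
$\nabla^2\zeta$ are bounded, and they vanish outside $\BB$. We define
$W=\zeta^2w$ on $\GG$, $W=0$ elsewhere, and
\[
  \DD^2=\FF+\NN(\dot U)+
  \begin{cases}\Gamma_v^2+\Gamma_w^2&\hbox{outside }\BB~,\\
  \NN(U)&\hbox{on }\BB~.\end{cases}
\]
Outside $\BB$ we have $W=w$. On $\GG\cap\BB$ we have
\begin{equation}\label{overlap}
  w^2+|\dot w|^2+|\nabla w|^2+\Gamma_w^2\le C\FF~,\qquad
  \Gamma_v^2\le C(\NN(U)+\FF)~.
\end{equation}
Assertions a) and d) follow from these remarks, \eqref{sigma} and
\eqref{bregman}. To obtain b), we multiply \eqref{eqw} by $\zeta^2$, set
$g_1=-\frac{\alpha c}2\zeta^2\la\dot U,\varphi\ra$, and use \eqref{Rbound}. The
terms containing derivatives of $\zeta$ are $O(\DD)$ and are supported in
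$\BB$, where $W\le C\DD$. They are thus $O(\DD^2/W)$.

\medskip\noindent{\em Step 5: proof of \eqref{W4}.} Let
\[
  I_0=\int\psi\Bigl(\NN(\dot U)+\frac{\en}{r^2}\Bigr)~,\qquad
  I_v=\int_{\BB^c}\psi\Gamma_v^2~,\qquad I_w=\int_{\BB^c}\psi\Gamma_w^2~.
\]
Both $\int\psi\FF$ and $\int\psi\|f\|^2$ are bounded by $CI_0$. If a unit cube
contains a point $z\in\BB$, the integral of $\NN(U)$ over that cube is at most
$C\Lambda(z)\le C\FF(z)$. By \eqref{logder}, this implies
$\int_\BB\psi\DD^2\le CI_0$. We now integrate \eqref{normal} against
$\psi\zeta^2$. For $r_0$ large, we obtain with \eqref{overlap}
\begin{equation}\label{Iv}
  I_v\,\le\,C_0I_w+CI_0~.
\end{equation}
Next, two integrations by parts give
\begin{align*}
  \int\psi|\nabla^2W|^2&=\int\psi|\Delta W|^2
  +\int\nabla\psi\cdot(\Delta W\,\nabla W-\nabla^2W\,\nabla W)~,\\
  \int\psi\frac{|\nabla W|^4}{(W+\epsilon)^2}
  &=\int\frac{\dv(\psi|\nabla W|^2\nabla W)}{W+\epsilon}
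  \le C_0\int\psi\frac{|\nabla W|^2}{W+\epsilon}
  \Bigl(|\nabla^2W|+\frac{|\nabla W|}r\Bigr)~.
\end{align*}
The second line is a weighted form of an inequality of Lions \& Villani
\cite{LV}. We apply the Cauchy--Schwarz inequality and let $\epsilon\to0$.
Using \eqref{W1} and then \eqref{Deltaw}, we find
\[
  I_w\,\le\,C_0\int\psi|\Delta W|^2+CI_0\,\le\,o(1)I_v+CI_0~.
\]
If $\delta$ is small enough, this inequality and \eqref{Iv} give
$I_v+I_w\le CI_0$.
\end{demo}

\section{Behavior of the amplitude at large scales}\label{sec6}

The aim of this section is to show that the parabolic rescalings of $W$
converge, locally uniformly, to solutions of the heat equation. We first
integrate \eqref{E1} and \eqref{E2}, taking \eqref{W4} into account. If $\psi$
has scale $r$ and $0\le T\le Kr^2$, then
\begin{gather}
  \int\psi\en_1(\tau+T)+\int_\tau^{\tau+T}\!\!\int\psi\DD^2
  \,\le\,C_K\int\psi\en_1(\tau)~,\label{C1}\\
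  \int\psi\nn(\tau+T)+T\int\psi\en_1(\tau+T)
  \,\le\,C_K\int\psi\nn(\tau)~.\label{C2}
\end{gather}
We denote by $[g]_r$ the supremum of the averages of $g\ge0$ over all balls of
radius $r$ in $\R^k$. With $\psi=e^{-\la(z-z_0)/r\ra}$, the inequalities above
give corresponding bounds for these suprema.

Equation \eqref{W3} degenerates where $W$ is small. This is where a groove
could absorb mass. The bound on $|\nabla W|^2/W$ in \eqref{W2} allows us to
remove that region at a logarithmically small cost.

\begin{lemma}\label{cutoff}
Given $A>0$ and $r\ge2$, there is a function $Z$ such that
$0\le W-Z\le\min(W,Ar^{-1/2})$ and
$\gamma\dot Z-\Delta Z=\partial_\tau\tilde g_1+\tilde g_2$ everywhere, with
\[
  |\tilde g_1|\le C\|\dot U\|~,\qquad
  |\tilde g_2|\le C\Bigl(\frac\DD{r^{1/2}}+\frac{r^{3/2}\DD^2}A
  +\frac\DD{\ln r}\,{\bf 1}_{\{W\le Ar^{-1/2}\}}\Bigr)~.
\]
\end{lemma}

\begin{demo}
Take $Z=\Theta(W)$, where $\Theta$ is smooth, $\Theta=0$ on $[0,A/r]$,
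$\Theta'=1$ on $[Ar^{-1/2},\infty)$, and $0\le\Theta''(x)\le C/(x\ln r)$. Then
$\tilde g_1=\Theta'g_1$ and
$\tilde g_2=\Theta'g_2-\Theta''\dot Wg_1-\Theta''|\nabla W|^2$. The bounds
follow from \eqref{W2} and \eqref{W3}, since $W\ge A/r$ on the support of
$\Theta'$.
\end{demo}

Given $\omega$, $z_0$, $\tau$, $r$ and $A$, we consider the rescaled functions
\begin{equation}\label{rescale}
  \hat W(z,s)=\frac1AW(z_0+rz,\tau+r^2s)~,\qquad
  \hat\DD(z,s)=\frac{r^2}A\DD(z_0+rz,\tau+r^2s)~.
\end{equation}
Suppose that $r\to\infty$ and that $\hat\DD$ stays bounded in $L^2_\loc$. Then
$\partial_s\hat W$ and $\nabla^2\hat W$ are bounded in $L^2_\loc$ by
\eqref{W2}. Moreover $|Z-W|/A\le r^{-1/2}$, the rescaled term $\tilde g_1/A$ is
$O(r^{-2})$ in $L^2_\loc$, and $r^2\tilde g_2/A$ is $O(1/\ln r)$ in $L^1_\loc$.
Hence
\begin{equation}\label{caloric}
  \gamma\partial_s\hat W-\Delta\hat W\to0\quad\hbox{in the sense of
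  distributions.}
\end{equation}
To obtain pointwise convergence, we have to show that the energy cannot
concentrate at small scales.

\begin{lemma}\label{decay}
There are $\lambda\in(0,1/2)$ and $r_1$ such that, for all $r\ge r_1$ and all
$\tau\ge\tau_0$,
\[
  [\en_1(\tau+r^2)]_{\lambda r}\,\le\,\lambda^{-1}[\en_1(\tau)]_r~.
\]
\end{lemma}

\begin{demo}
Fix $\lambda$, take any sequence of parameters with $r\to\infty$, and set
$A^2=r^2[\en_1(\tau)]_r$. By \eqref{C1} we may assume that $A>0$. By \eqref{C1}
and \eqref{W1}, the functions $\nabla\hat W$ and $\hat\DD$ are bounded in
$L^2(B\times(0,1))$, uniformly over all unit balls $B$. After subtracting
constants and extracting a subsequence, $\hat W$ therefore converges strongly
in $L^2((0,1),H^1_\loc)$. The limit solves the heat equation by
\eqref{caloric}, so its gradient is bounded by a constant $C$ for $s\ge1/2$.

We now apply \eqref{C1} at the scale $\lambda r$, and average over the initial
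times $s\in(1-\lambda^2,1)$. In view of \eqref{W2},
\[
  \fint_{B_{\lambda r}(z_0)}\en_1(\tau+r^2)\,\le\,
  \frac{C\,[\en_1(\tau)]_r}{\lambda^{k+2}}\int_{1-\lambda^2}^1\int
  e^{-|z|/\lambda}\Bigl(|\nabla\hat W|^2+\frac{\hat\DD^2}{r^2}\Bigr)\dd z\dd s~.
\]
As $r\to\infty$, the right-hand side is at most $(C_1+o(1))[\en_1(\tau)]_r$,
where $C_1\ge1$ does not depend on $\lambda$ nor on the sequence. It suffices
to take $\lambda=1/(3C_1)$.
\end{demo}

\begin{prop}\label{limit}
Consider a sequence of parameters in \eqref{rescale} such that $r\to\infty$ and
$[\nn(\tau)]_r\le CA^2$. Then a subsequence of $\hat W$ converges, locally
uniformly on $\R^k\times(0,\infty)$, to a solution $W_\infty\ge0$ of
$\gamma\partial_sW_\infty=\Delta W_\infty$. On each strip
$\R^k\times[s_1,s_2]$ with $s_1>0$, the function $W_\infty$ is bounded and
$A^{-2}\FF(z_0+rz,\tau+r^2s)\to0$ uniformly.
\end{prop}

\begin{demo}
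The constants may now depend on $s_1$ and $s_2$. By \eqref{C2} we have
$[\en_1]_r\le CA^2/r^2$ for $s\in[s_1/2,s_2]$. We iterate Lemma~\ref{decay},
starting from the scale $r'=\sqrt{s_1}\,r/4$. The total time needed is less
than $2r'^2$, so that
\[
  [\en_1]_\varrho\,\le\,\frac{CA^2}{r\varrho}\qquad
  \hbox{for } r_0\le\varrho\le r'\hbox{ and } s\in[3s_1/4,s_2]~.
\]
In particular $\FF\le CA^2/r$. Let
$Q_\varrho=B_\varrho(z')\times(\tau'-\varrho^2,\tau')$, where $(z',\tau')$
corresponds to any point of the strip. By \eqref{C1}, \eqref{W1} and
\eqref{W2},
\[
  \fint_{Q_\varrho}\Bigl(\varrho^2|\nabla W|^2+\varrho^4|\dot W|^2\Bigr)
  \,\le\,CA^2\,\frac\varrho r~.
\]
By Poincar\'e's inequality, the mean square deviation of $W$ on $Q_\varrho$ is
at most $CA^2\varrho/r$. Summing over dyadic scales, we see that the averages
of $W$ on $Q_\varrho$ and on $Q_{r_0}$ differ by at most $CA\sqrt{\varrho/r}$.
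The average on $Q_{r'}$ is $O(A)$ by \eqref{C2}. Hence
$\fint_{Q_{r_0}}W^2\le CA^2$. By \eqref{W1} and \eqref{logder}, it follows that
$\Lambda\le CA^2$ and $W+|\nabla W|+|\dot W|\le CA$ on $Q_{r_0}$. A
$CA$-Lipschitz function whose mean square deviation on $Q_{r_0}$ is $o(A^2)$
has oscillation $o(A)$ there. Therefore
\[
  \Bigl|W(z',\tau')-\fint_{Q_\varrho}W\Bigr|\,\le\,
  A\bigl(C\sqrt{\varrho/r}+o(1)\bigr)~.
\]
So $\hat W$ is bounded and asymptotically equicontinuous on the strip. Its
limits solve the heat equation by \eqref{caloric}, because $\hat\DD$ is bounded
in $L^2_\loc$ by \eqref{C1}.
\end{demo}

\section{Convergence to an expanding front}\label{sec7}

Let $G_s(z)=(\gamma/4\pi s)^{k/2}e^{-\gamma|z|^2/4s}$ be the heat kernel. The
main result of this section is:

\begin{prop}\label{gauss}
There is a function $m_\infty:S^{d-1}\to(0,\infty)$, bounded and bounded away
from zero, such that
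\[
  \tau^{k/2}W(0,\tau)\to m_\infty(\omega)G_1(0)~,\qquad
  \tau^k\FF(0,\tau)\to0~,
\]
as $\tau\to+\infty$, uniformly in $\omega$.
\end{prop}

Proposition~\ref{speed} only tells us that $\Lambda$ does not decay
exponentially. The first step is to improve this, using the positivity of $W$.

\begin{lemma}\label{lower}
There is $N>0$ such that $\int\nn(\tau)\ge\kappa\tau^{-2N}$ for all
$\tau\ge\tau_0$ and all $\omega$.
\end{lemma}

\begin{demo}
Let $S(\tau)^2=\max_z(\Lambda+\FF)$, so that $[\nn]_r\le CS^2$. We claim that
there are $\theta\in(0,1)$ and $T_0$ such that, for all $\omega$, $\tau$ and
$T\ge T_0$,
\begin{equation}\label{harnack}
  S(\tau+T)\ge\theta S(\tau)\quad\Longrightarrow\quad
  S(\tau+3T)\ge\theta S(\tau+T)~.
\end{equation}
Indeed, fix $\theta$ and take a sequence with $T\to\infty$ which satisfies the
first inequality. Apply Proposition~\ref{limit} with $r=\sqrt T$, $A=S(\tau)$,
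and $z_0$ a maximum point of $\Lambda+\FF$ at time $\tau+T$. By \eqref{W1},
\[
  \theta\le\limsup\frac{S(\tau+T)}A\le C_1W_\infty(0,1)~,\qquad
  \liminf\frac{S(\tau+3T)}A\ge\frac{W_\infty(0,3)}{C_1}~,
\]
where $C_1$ is independent of $\theta$. Since $W_\infty\ge0$ and $s^{k/2}G_s$
increases with $s$, we have $W_\infty(0,3)\ge3^{-k/2}W_\infty(0,1)$. This
proves \eqref{harnack} for any $\theta<\min(1,3^{-k/2}C_1^{-2})$.

By Proposition~\ref{speed} and Lemma~\ref{speedlem}, $S$ does not decay
exponentially. As $S$ is continuous, for each $\omega$ there is a time
$\tau_\omega$ such that $S(\tau_\omega+T_0)>\theta S(\tau_\omega)$. This strict
inequality persists, with the same $\tau_\omega$, for nearby directions. For
all these directions, iterating \eqref{harnack} gives
$S(\tau_\omega+(2^j-1)T_0)\ge\theta^jS(\tau_\omega)$. To conclude, we recall
that $S^2\le C\int\nn$, that $\int\nn$ is nonincreasing, and that the sphere is
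compact.
\end{demo}

We now study the mass of $W$ and a localized norm of the solution:
\[
  m(\tau)=\int W~,\qquad
  X(\tau)^2=\tau^{k/2}\int e^{\la z/\sqrt\tau\ra}\,\nn~.
\]
We have $m\le CX$ by \eqref{W1}, and $X(\tau')\le CX(\tau)$ for
$\tau'\in[\tau,32\tau]$ by \eqref{C2}.

\begin{lemma}\label{duhamel}
Let $\tau$ be large, $r=\sqrt\tau$, and $A=r^{-k}X(\tau)$. If
$2\tau\le\tau'\le\tau''\le32\tau$, then
\[
  \bigl\|W(\tau'')-G_{r+\tau''-\tau'}*W(\tau')\bigr\|_{L^1}\,\le\,
  CX(\tau)\Bigl(\frac1{r^{1/4}}+\frac{\Pi^{1/2}}{\ln r}\Bigr)~,
\]
where
\[
  \Pi\,=\,\frac1{r^{k+2}}\int_{\tau'}^{\tau''}\!\!\int
  e^{-|z|/r}\,{\bf 1}_{\{W\le Ar^{-1/2}\}}\,\le\,C~.
\]
\end{lemma}

\begin{demo}
Let $\psi=e^{\la z/r\ra}$ and $X=X(\tau)$. By \eqref{C1} and \eqref{C2}, we have
on the time interval $[2\tau,32\tau]$
\[
  \int\psi W^2\le\frac{CX^2}{r^k}~,\qquad
  \int\psi\bigl(|\nabla W|^2+\|\dot U\|^2\bigr)+
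  \int_{2\tau}^{32\tau}\!\!\int\psi\DD^2\le\frac{CX^2}{r^{k+2}}~.
\]
Let $Z$ be given by Lemma~\ref{cutoff}. H\"older's inequality yields
\[
  \|W-Z\|_{L^1}\le\frac{A^{1/2}}{r^{1/4}}\int W^{1/2}\le\frac{CX}{r^{1/4}}~,
  \qquad \|\nabla W\|_{L^1}+\|\tilde g_1\|_{L^1}\le\frac{CX}r~,
\]
\[
  \int_{\tau'}^{\tau''}\|\tilde g_2\|_{L^1}\le
  CX\Bigl(\frac1{r^{1/2}}+\frac{\Pi^{1/2}}{\ln r}\Bigr)~.
\]
In particular $\|W-G_r*W\|_{L^1}\le CXr^{-1/2}$. It remains to integrate over
$s\in[\tau',\tau'']$ the identity
\[
  \frac{\dd}{\dd s}\,G_{r+\tau''-s}*(\gamma Z-\tilde g_1)(s)\,=\,
  G_{r+\tau''-s}*\tilde g_2+\frac1\gamma\,\Delta G_{r+\tau''-s}*\tilde g_1~.
\]
As $\|\Delta G_s\|_{L^1}\le C/s$, the last term contributes at most
$CXr^{-1}\ln r$.
\end{demo}

\noindent{\bf Proof of Proposition~\ref{gauss}:} For large $j$ we set
$X_j=X(4^j)$ and $m_j=m(2\cdot4^j)$. Lemma~\ref{duhamel} gives
\begin{equation}\label{rec1}
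  |m_{j+1}-m_j|\,\le\,CX_j/j~.
\end{equation}

\noindent{\em Step 1: the mass controls the norm.} For every $\epsilon>0$ there
is $C_\epsilon$ such that, for $j$ large enough and all $\omega$,
\begin{equation}\label{rec2}
  X_{j+1}\,\le\,\epsilon X_j+C_\epsilon m_j~.
\end{equation}
Otherwise we would have $X_{j+1}>\epsilon X_j$ and $m_j/X_j\to0$ along a
sequence $j\to\infty$. Apply Proposition~\ref{limit} with $z_0=0$, $\tau=4^j$,
$r=2^j$ and $A=r^{-k}X_j$. The limit $W_\infty$ vanishes at $s=1$, hence at
$s=3$. By \eqref{W1}, the region $|z|\le Rr$ then contributes $o(X_j^2)$ to
$X_{j+1}^2$, for any fixed $R$. The region $|z|\ge Rr$ contributes at most
$Ce^{-R/2}X_j^2$, by \eqref{C2} with the stronger weight $e^{\la z/r\ra}$. So
$X_{j+1}/X_j\to0$, a contradiction.

Choose $\epsilon\le1/4$ with $2\epsilon<4^{-N}$, and let
$K=C_\epsilon/\epsilon$. If $X_j>Km_j$, then $X_{j+1}\le2\epsilon X_j$ by
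\eqref{rec2}. Since $X_j\ge\kappa4^{-Nj}$ by Lemma~\ref{lower}, this can only
last for a number of steps which is bounded uniformly in $\omega$. If on the
contrary $X_j\le Km_j$ and $j$ is large, then $m_{j+1}\ge m_j/2$ by
\eqref{rec1}, and $X_{j+1}\le4\epsilon Km_{j+1}\le Km_{j+1}$. There is thus an
integer $j_1$, independent of $\omega$, such that
\begin{equation}\label{Xm}
  X_j\,\simeq\,m_j\,\simeq\,m_{j+1}\qquad\hbox{for all } j\ge j_1~.
\end{equation}

\noindent{\em Step 2: the mass converges.} The error $1/j$ in \eqref{rec1} is
not summable, but we can now show that $\Pi$ is small. Let $\tau=4^j$, with $r$
and $A$ as in Lemma~\ref{duhamel}. By \eqref{Xm}, at least half of the mass
$m_j$ lies in a ball $|z|\le Cr$. Consequently, for $\tau''\in[8\tau,32\tau]$,
\[
  G_{r+\tau''-2\tau}*W(2\tau)\,\ge\,\kappa A\,e^{-C_1|z|^2/r^2}~.
\]
The left-hand side differs from $W(\tau'')$ by at most $CAr^k/j$ in $L^1$.
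Define $R$ by $C_1R^2=\frac12\ln j$. For large $j$, the set of points
$|z|\le Rr$ where $W(\tau'')\le Ar^{-1/2}$ has therefore measure at most
$Cr^kj^{-1/2}$. On the time interval $[8\tau,32\tau]$ we thus have
$\Pi\le C(j^{-1/2}+e^{-R/2})$. A second application of Lemma~\ref{duhamel}
gives
\[
  |m(\tau'')-m_{j+1}|\,\le\,C\,m_{j+1}\,\frac{e^{-\kappa\sqrt{\ln j}}}j~,\qquad
  \tau''\in[2\cdot4^{j+1},2\cdot4^{j+2}]~.
\]
These relative errors are summable in $j$, and $m_{j_1}$ is bounded above and
away from zero uniformly in $\omega$. Hence $m(\tau)$ converges, uniformly in
$\omega$, to a limit $m_\infty(\omega)$ with the announced properties. By
\eqref{Xm}, $X$ is bounded.

\medskip\noindent{\em Step 3: the profile.} Take any sequences
$\tau\to\infty$ and $\omega$, along which $m_\infty(\omega)$ has a limit $m_0$.
We apply Proposition~\ref{limit} from the initial times $s_0\tau$, with $s_0>0$
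arbitrarily small. We find that $\tau^k\FF(0,\tau)\to0$, and that a subsequence
of $\tau^{k/2}W(\sqrt\tau z,\tau s)$ converges locally uniformly to a solution
$W_\infty\ge0$ of the heat equation on $\R^k\times(0,\infty)$. Since $X$ is
bounded,
\[
  \int e^{|z|/\sqrt s}\,W_\infty(z,s)^2\dd z\le Cs^{-k/2}~,\qquad
  \int W_\infty(z,s)\dd z=m_0~.
\]
Thus $W_\infty(\cdot,s)$ converges to $m_0$ times the Dirac mass as $s\to0$,
and $W_\infty=m_0G_s$. We conclude by evaluating at $(z,s)=(0,1)$.
\hfill$\square$

\begin{coro}\label{front}
There is a bounded function $\sigma_\infty:S^{d-1}\to\R$ such that, if
\[
  \xi(x,t)=\gamma_*|x|-c_*t+\frac{d-1}{c_*}\ln t-\sigma_\infty(x/|x|)~,
\]
then for every $K$ we have $\sup_{\xi(x,t)\ge-K}|u(x,t)-h(\xi(x,t))|\to0$ as
$t\to+\infty$. The function $\sigma_\infty$ is continuous.
\end{coro}

\begin{demo}
By Proposition~\ref{gauss} and \eqref{W1}, $\FF/\Lambda\to0$ at $z=0$ as
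$\tau\to+\infty$, uniformly in $\omega$. By Proposition~\ref{reduction}\,d),
\[
  \bar y(0,\tau)=-\frac kc\ln\tau+b(\omega)+o(1)~,\qquad
  b(\omega)=\frac2c\ln\frac{m_\infty(\omega)G_1(0)}{\|h'\|}~.
\]
By Lemma~\ref{flat}, $U(y,0,\tau)-h(y-\bar y(0,\tau))\to0$ uniformly for
$y\ge\bar y(0,\tau)-K$. We set $\sigma_\infty=b+\frac kc\ln\gamma$.

Given $x$, we use the frame of direction $\omega=x/|x|$, in which $z=0$,
$y=\gamma|x|-ct$ and $\tau=(t-\alpha cy)/\gamma$. If $\xi\ge-K$ and $y\le0$,
then $y=O(\ln t)$, so that $y-\bar y(0,\tau)=\xi+o(1)$. If $y\ge0$, then
$\xi\to+\infty$, and either $u(x,t)=0$ or $y-\bar y(0,\tau)\to+\infty$. This
proves the convergence. Finally, we compare the values of the continuous
function $u(\cdot,t)$ at $\varrho\omega$ and $\varrho\omega'$, where
$\xi(\varrho\omega,t)=0$. Letting $\omega'\to\omega$ and then $t\to+\infty$, we
obtain $h(\sigma_\infty(\omega)-\sigma_\infty(\omega'))\to h(0)$. Hence
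$\sigma_\infty$ is continuous.
\end{demo}

\section{Relaxation behind the front}\label{sec8}

It remains to show that $u$ converges to $1$ in the region enclosed by the
front. We return to the original variables, $\nabla$ being again the full
gradient, and we use the density
\[
  \bar\en=\frac\alpha2u_t^2+\frac12|\nabla u|^2+V(u)-V(1)\,\simeq\,
  u_t^2+|\nabla u|^2+(u-1)^2~.
\]
A subset of space-time will be called {\em clean} if $|u-1|\le\epsilon_0$ on
it.

\begin{lemma}\label{clean}
Suppose that $B_\varrho(x_0)\times[t_1-\varrho,t_1]$ is clean, with
$\varrho\ge1$ and $t_1\ge\varrho$.\\
{\bf a)} One has $\int_{B_{\varrho/2}(x_0)}\bar\en(x,t_1)\dd x\le
Ce^{-\nu\varrho}$, for some $\nu>0$ independent of $\varrho$, $x_0$, $t_1$.\\
{\bf b)} Given $M>0$, if $\varrho$ is larger than some $\varrho(M)$, then
$|u(x_0,t_1+M\varrho)-1|\le\epsilon_0$.
\end{lemma}

\begin{demo}
Let $\psi=\min(1,e^{-\epsilon(|x-x_0|-\varrho/2)})$, and let
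\[
  \Phi(t)=\int_{\R^d}\psi\Bigl(\bar\en+\kappa_0\alpha(u-1)u_t
  +\frac{\kappa_0}2(u-1)^2\Bigr)\dd x~,
\]
with $\epsilon\ll\kappa_0\ll1$. Then $\Phi\simeq\int\psi\bar\en$, and
\[
  \Phi'+\kappa\Phi\,\le\,C\int_{|u-1|>\epsilon_0}\psi\dd x\,\le\,
  C\varrho^de^{-\epsilon\varrho/2}\qquad\hbox{on }[t_1-\varrho,t_1]~.
\]
Since $\Phi(t_1-\varrho)\le C\varrho^d$, this proves a). For b), we take
$\psi=e^{-\epsilon|x-x_0|}$ with $\epsilon=\min(\nu,1/(4M))$. By a), we have
$\int\psi\bar\en(t_1)\le C_\epsilon e^{-\epsilon\varrho/4}$. Moreover
\[
  \frac{\dd}{\dd t}\int\psi\bar\en\,\le\,
  \int\psi\bigl(-u_t^2+\epsilon|u_t||\nabla u|\bigr)\,\le\,
  \frac{\epsilon^2}2\int\psi\bar\en~.
\]
Hence $\int\psi\bar\en(t_1+M\varrho)\le C_\epsilon e^{-\epsilon\varrho/8}$, and
b) follows because $u$ is Lipschitz.
\end{demo}

\noindent{\bf Proof of Theorem~\ref{main}:} It is clear that c) implies a).

\medskip\noindent{\em b) implies c).} Let
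$R(t)=s_*t-\frac{d-1}{c_*\gamma_*}\ln t$, so that $\xi=\gamma_*(|x|-R(t))+O(1)$.
By Corollary~\ref{front}, there is $K_0$ such that, for every $K$, the shell
\begin{equation}\label{shell}
  \{t\ge T\,,\ R(t)-K\le|x|\le R(t)-K_0\}
\end{equation}
is clean if $T$ is large enough. Let $M=4/s_*$ and $\varrho>\varrho(M)$. Take
$K=K_0+\varrho+2s_*(M+1)\varrho$ and a corresponding $T$. We claim that
\[
  \Omega=\{t\ge T\,,\ R_-(t)\le|x|\le R(t)-K_0\}~,\qquad
  R_-(t)=R(T)-\frac K2+\frac{t-T}M~,
\]
is clean. Let $(x_0,t_0)$ be a point of $\Omega$ outside the shell
\eqref{shell}, and let $t_1=t_0-M\varrho$. From $R_-(t_0)\le R(t_0)-K$ and
$R'\le s_*$ we deduce that $t_0-T\ge K/(2s_*)\ge(M+1)\varrho$. For
$(x,t)\in B_\varrho(x_0)\times[t_1-\varrho,t_1]$, we then have $t\ge T$ and
\[
  R_-(t)\le R_-(t_0)-\varrho\le|x|\le R(t_0)-K+\varrho\le R(t)-K_0~.
\]
This cylinder is thus contained in $\Omega$. The claim follows from
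Lemma~\ref{clean}\,b), by induction on time intervals of length $M\varrho$.

Let now $t_n\to+\infty$ and $\xi(x_n,t_n)\to-\infty$. In view of
Corollary~\ref{front}, it suffices to prove that $u(x_n,t_n)\to1$. If
$|x_n|\ge\frac25s_*t_n$, this follows from Lemma~\ref{clean}\,a), because
$\Omega$ contains arbitrarily large cylinders ending at $(x_n,t_n)$. The same
lemma shows that the integral of $\bar\en$ over
$\{\frac12s_*t\le|x|\le\frac35s_*t\}$ decays exponentially in time. Let
$\phi=\chi(|x|/(s_*t))$, where $\chi\ge0$ is smooth, equal to $1$ on
$[0,\frac12]$ and to $0$ on $[\frac35,\infty)$. Then
\[
  \frac{\dd}{\dd t}\int\phi\,\bar\en\dd x\,=\,-\int\phi\,u_t^2\dd x
  +O(e^{-\kappa t})~.
\]
So $\int\phi\,\bar\en\dd x$ is bounded and $\int\phi\,u_t^2\dd x$ is integrable
in time. If $|x_n|\le\frac25s_*t_n$, every limit of $u(x_n+\cdot,t_n+\cdot)$ is
therefore a stationary solution $u_\infty$ on which $\bar\en$ is integrable.
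Pohozaev's identity reads
\[
  \int_{\R^d}\Bigl(\frac{d-2}2|\nabla u_\infty|^2
  +d\,\bigl(V(u_\infty)-V(1)\bigr)\Bigr)\dd x\,=\,0~,
\]
and shows that $u_\infty\equiv1$ since $d\ge2$. This proves \eqref{conv}.

\medskip\noindent{\em a) implies b).} Assume that a) holds and that $E(t)\ge0$
for all $t$. Then $u_t$ is square integrable on $\R^d\times(0,\infty)$. By
Proposition~\ref{bounds}, all limits of translates $u(x_n+\cdot,t_n+\cdot)$
with $t_n\to+\infty$ are stationary solutions. By (AW), a bounded stationary
solution which is at least $1-\epsilon_0$ on a ball of radius $R_1$ is
identically $1$. Therefore, if $t$ is large enough and
$u(\cdot,t)\ge1-\epsilon_0$ on some ball of radius $R_1$, the same inequality
holds on the concentric ball of radius $R_1+1$. By a) there is such a ball, and
by iteration $u(\cdot,t)\ge1-\epsilon_0$ on all of $\R^d$. This is impossible,
because $u(\cdot,t)$ has compact support. \hfill$\square$

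\end{document}
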